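\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\rad}[1]{\sqrt[p^\infty]{#1}}
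\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}

\title[The Bogomolov--Positselski conjecture]{The Bogomolov--Positselski conjecture for curves over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime and let $\KK$ be a field of positive characteristic and of transcendence degree at most two over its prime field. We show that adjoining all $p$-power roots of all elements of $\KK$ produces a field of $p$-cohomological dimension at most one. This proves Positselski's strong extension of Bogomolov's conjecture, and hence the Bogomolov--Positselski conjecture, for function fields of curves over global function fields. The constant field may be finite, and the strong form needs no roots of unity.

The proof rests on a statement of Bass--Tate type for extensions of arbitrary degree. If $E/\FF_\ell(s,t)$ is finite Galois, then, up to torsion and unramified classes, $K_2(E)$ is generated by symbols with one entry in $\FF_\ell(s,t)$. We obtain it from a sieve and a second moment estimate.
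\end{abstract}

\maketitle

\section{Introduction}

\subsection{Radical extensions and their Galois groups}
Let $p$ be a prime. For a field $\KK$ put
\[
\rad{\KK}:=\KK\bigl(\sqrt[p^n]{a}: a\in\KK,\ n\geq 1\bigr),
\]
where all roots are adjoined. Bogomolov \cite{Bog} conjectured that the commutator subgroups of the Sylow pro-$p$ subgroup and of the maximal pro-$p$ quotient of $G_\KK$ are free whenever $\KK$ contains an algebraically closed field. Positselski removed this hypothesis by passing to $\rad{\KK}$, and proposed two statements \cite[Conjectures 1 and 2]{Pos}.

\begin{conj}[Positselski]\label{conj:strong}
For every field $\KK$ one has $\cd_p(\rad{\KK})\leq 1$.
\end{conj}

\begin{conj}[Bogomolov--Positselski]\label{conj:BP}
If $\KK$ contains a primitive $p^{\text{th}}$ root of unity, and $\sqrt{-1}$ if $p=2$, then the maximal pro-$p$ Galois group of $\rad{\KK}$ is a free pro-$p$ group.
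\end{conj}

The first conjecture implies the second \cite[Section 1.3]{Pos}. Positselski observed that Conjecture~\ref{conj:strong} holds for global fields, where the roots of unity already suffice, and that it passes from the residue field to a complete discretely valued field. He also derived Conjecture~\ref{conj:BP} from a Koszulity hypothesis on Milnor $K$-theory.

Quadrelli and Weigel \cite{QW} reformulated Conjecture~\ref{conj:BP} as the injectivity of one Hochschild--Serre differential $d_2^{2,1}$, and verified it for pro-$p$ groups of elementary type. Feuerpfeil \cite{Feu} connected the two criteria and proved the Koszulity hypothesis for groups of elementary type. These groups are finitely generated, unlike the Galois groups of the function fields considered here.

In dimension two, the maximal abelian extension is known to have cohomological dimension one for $k(\!(x,y)\!)$ with $k$ separably closed (Colliot-Th\'el\`ene--Ojanguren--Parimala \cite{COP} and Harbater \cite{Har}), and for meromorphic function fields of Stein surfaces (Benoist \cite[Theorem 8.1]{Ben}). Jarden and Pop \cite{JP} treated function fields of curves over PAC fields. Radicals are well suited to removing ramification; see also \cite{CGR}. On a projective surface one must in addition split the unramified Brauer classes of all finite covers.

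\subsection{Main results and structure of the paper}
We settle both conjectures, in positive characteristic, in the first dimension beyond that of global fields.

\begin{mainthm}\label{thm:A}
Let $\KK$ be a field of characteristic $\ell>0$ and of transcendence degree at most two over $\FF_\ell$. Then $\cd_p(\rad{\KK})\leq 1$ for every prime $p$. In particular, Conjectures~\ref{conj:strong} and~\ref{conj:BP} hold for $\KK$.
\end{mainthm}

The theorem applies to the function field of every curve over a global function field. Its strongest instance is $\KK=\FF_\ell(s,t)$. It says that the radicals of rational functions with coefficients in the \emph{prime field} split every $p$-primary Brauer class on every surface over $\overline{\FF}_\ell$, viewed as a cover of the plane. Under the hypothesis of Conjecture~\ref{conj:BP}, it also shows that $d_2^{2,1}$ is injective for these fields, and that the surjectivity statement of Merkurjev--Suslin type in \cite[Section 4.1]{Feu} holds for them.

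We do not use Koszulity. A lemma of Bass and Tate \cite{BT} shows that $K_2(E)$ is generated by the symbols $\{u,b\}$ with $u\in K^\times$ and $b\in E^\times$ when $[E:K]\leq 3$. We prove a substitute in every degree.

\begin{mainthm}\label{thm:B}
Let $E$ be a finite Galois extension of $K=\FF_\ell(s,t)$, and let $Y$ be the minimal resolution of the normalization of $\PP^2$ in $E$. For every $\alpha\in K_2(E)$ there are an integer $m\geq1$ and elements $u_i\in K^\times$, $b_i\in E^\times$ such that $m\alpha-\sum_i\{u_i,b_i\}$ has trivial tame symbol along every curve on $Y$.
\end{mainthm}

\begin{maincor}\label{cor:C}
\begin{enumerate}
\item If $\KK$ is as in Theorem~\ref{thm:A}, then its maximal solvable extension has cohomological dimension at most one.
\item If $\KK$ has finite transcendence degree $d\geq 2$ over $\FF_\ell$, then $\cd_p(\rad{\KK})\leq d-1$.
\item Conjecture~\ref{conj:strong} holds for every complete discretely valued field, of any characteristic, whose residue field is as in Theorem~\ref{thm:A}.
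\end{enumerate}
\end{maincor}

The idea of the proof is the following. A functional that kills the tame symbols of all $\{u,b\}$ is a function $c$ on pairs (curve, point). It satisfies one linear equation for each pair $(D,Z)$, where $D$ is a curve on the base and $Z$ is a curve on $Y$. Usually $D\cap Z$ contains a point of large degree, so that the equation has an unknown of its own. We keep only the pairs for which $D\cap Z$ splits into a bounded number of points of nearly equal degree. The resulting system is heavily overdetermined, and a second moment estimate shows that it has only the obvious solutions.

Collecting split relations is the principle of index calculus \cite{Adl}. The use of a quadratic form to prove exactness is in the spirit of Garland \cite{Gar}. We remove the influence of small primes by a version of the $W$-trick of Green and Tao \cite{GT}.

We do not prove either conjecture in general. In higher dimension the intersections $D\cap Z$ are no longer finite, and they split too rarely for our argument. For curves over number fields the finiteness used in Section~\ref{sec:proofA} fails.

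Section~\ref{sec:cycles} reduces the theorems to a global and a local proposition, and Section~\ref{sec:tools} collects some tools. The local proposition is proved in Section~\ref{sec:local}, and the global one in Sections~\ref{sec:sieve} and~\ref{sec:rigid}.

\section{Cycles of symbols and the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:cycles}

\subsection{Flags}
Let $K$, $E$ and $Y$ be as in Theorem~\ref{thm:B}. The group $\Delta=\operatorname{Gal}(E/K)$ acts on the smooth projective surface $Y$. Let $\FF_q$, with $q=\ell^e$, be the constant field of $E$. Degrees are taken over $\FF_q$, and $|P|$ is the cardinality of the residue field $\kappa(P)$ of a closed point $P$.

Fix a nonempty affine open set $U\subseteq\operatorname{Spec}\FF_\ell[s,t]$ that is disjoint from the line $t=0$ and over which the normalization in $E$ is \'etale. Its preimage $Y_U\subseteq Y$ is a $\Delta$-torsor $\pi\colon Y_U\to U$. The finitely many curves on $Y$ that miss $Y_U$ are called \emph{special}.

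A \emph{flag} $\beta$ consists of an integral curve $C\subseteq Y$ and a closed point of its normalization. The image $P\in Y$ of this point is the \emph{center} of $\beta$. If $C$ is smooth at $P$, we write $\beta=(C,P)$. Let $\partial_C\{a,b\}=\pm\, b^{v_C(a)}a^{-v_C(b)}|_C$ be the tame symbol. For $\alpha\in K_2(E)$ put
\[
\cyc(\alpha)=\sum_C\dv(\partial_C\alpha),
\]
a finite formal sum of flags. We call a finite sum $\sum n_\beta\beta$ \emph{closed} if $\sum n_\beta\deg\beta$ vanishes when taken over the flags on any one curve, and also when taken over the flags with any one center. Each $\cyc(\alpha)$ is closed, by the product formula and because the Gersten complex is a complex.

Let $\cR_E$ be the $\QQ$-span of the elements $\cyc\{u,b\}$ with $u\in K^\times$ and $b\in E^\times$.

\begin{defn}
A real-valued function $c$ on flags is \emph{admissible} if its linear extension vanishes on $\cR_E$. It is \emph{trivial} if $c(\beta)=(\lambda_C+\eta_P)\deg\beta$, where $\lambda_C$ depends only on the curve and $\eta_P$ only on the center of $\beta$.

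A flag on $C$ with center $P$ is \emph{good} if $P\in Y_U$ and the reduced curve $\bigcup_{\delta\in\Delta}\delta C$ is smooth at $P$.
\end{defn}

Trivial functions vanish on closed sums, so they are admissible. A rational sum of flags lies in $\cR_E$ if and only if every admissible function vanishes on it.

\begin{prop}\label{prop:global}
Every closed rational sum of good flags lies in $\cR_E$.
\end{prop}

\begin{prop}\label{prop:local}
An admissible function that vanishes on all good flags vanishes on $\cyc(K_2(E))$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $c$ be admissible. By Proposition~\ref{prop:global} and linear algebra, $c$ agrees with a trivial function on the good flags. Subtracting that function and applying Proposition~\ref{prop:local} gives $c(\cyc\alpha)=0$. Hence $\cyc\alpha\in\cR_E$, so that $\cyc(m\alpha-\sum\{u_i,b_i\})=0$ for suitable $m\geq1$, $u_i$ and $b_i$. All tame symbols of this element are then constants, hence roots of unity, and almost all are trivial. Passing to a further multiple finishes the proof.\qed

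\subsection{Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:C}}\label{sec:proofA}
We use the standard properties of cohomological dimension \cite[Chapter II]{SerGC}. We may assume $p\neq\ell$. Since $\cd_p\FF_\ell(\mu_{p^\infty})=0$, the case of transcendence degree at most one is clear. Cohomological dimension does not increase in algebraic extensions, so it remains to treat $\KK=K$.

Let $L$ be a finite separable extension of $\rad{K}$. We must show that $\rmH^2(L,\mu_p^{\otimes2})=0$. By the Merkurjev--Suslin theorem \cite{MS}, this group is generated by classes of symbols $\alpha=\{a,b\}$ with $a,b\in L^\times$. Write $\alpha_n$ for the class of $\alpha$ with coefficients in $\mu_{p^n}^{\otimes 2}$. Choose a finite Galois extension $E/K$ containing $a$ and $b$, and write $m\alpha=\sum\{u_i,b_i\}+\alpha'$ as in Theorem~\ref{thm:B}.

By purity, $\alpha'_n$ comes from $\rmH^2(Y,\mu_{p^n}^{\otimes2})$. By the Weil conjectures \cite{Del}, Frobenius does not have the eigenvalue $1$ on $\rmH^i(Y_{\overline{\FF}_q},\QQ_p(2))$ for $i\leq3$. Hence $\rmH^2(Y,\ZZ_p(2))$ and $\rmH^3(Y,\ZZ_p(2))$ are finite, and one integer $m'\geq1$ kills $\alpha_n'$ for all $n$.

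The elements $u_i$ are $p^n$-th powers in $L$. So $mm'\alpha_n$ vanishes over $EL$, and $[EL:L]\,mm'\alpha_n$ vanishes over $L$, for every $n$. For large $n$ this gives $p^{n-1}\alpha_n=0$ over $L$. Now $p^{n-1}\alpha_n$ is the image of $\alpha_1$ under
\[
\rmH^2(L,\mu_p^{\otimes2})\longrightarrow \rmH^2(L,\mu_{p^n}^{\otimes2}),
\]
and this map is injective by Kummer theory, because $\mu_{p^\infty}\subseteq L$. Thus $\alpha_1=0$, which proves Theorem~\ref{thm:A}.

The maximal solvable extension of $\KK$ contains $\rad{\KK}$ for every $p\neq\ell$, which gives part (1) of Corollary~\ref{cor:C}. In part (2), the field $\rad{\KK}$ has transcendence degree $d-2$ over a copy of $\rad{K}$. Part (3) follows from Positselski's result on complete discretely valued fields \cite[Section 1.2 and Appendix]{Pos}.\qed

\section{Sections with prescribed zeros}\label{sec:tools}

Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $\FF_q$, with class number $H_0$. For a divisor $\ff>0$, let $\Cl_\ff$ be the ray class group. Its degree zero part has order
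\begin{equation}\label{eq:ray}
H_\ff=\frac{H_0\,q^{\deg\ff}}{q-1}\prod_{y\mid\ff}\bigl(1-|y|^{-1}\bigr).
\end{equation}

\begin{lem}\label{lem:weil}
For $i=1,\dots,a$, let $\mathcal{Q}_i$ be a set of closed points of degree $j_i$, prime to $\ff$, that omits at most $\kappa q^{j_i/2}$ points of this degree. Put $\Xi=g+\deg\ff+\kappa$. Then $|\mathcal{Q}_i|=q^{j_i}/j_i+O(\Xi q^{j_i/2})$. The number of tuples in $\prod\mathcal{Q}_i$ whose sum lies in a given class of $\Cl_\ff$ of degree $\sum j_i$ is
\[
H_\ff^{-1}\prod_i|\mathcal{Q}_i|+O_a\Bigl(\prod_i\Xi q^{j_i/2}\Bigr).
\]
\end{lem}

\begin{proof}
Let $\chi$ be a character of $\Cl_\ff$ of finite order that is nontrivial in degree zero. Its $L$-function is a polynomial of degree at most $2g-2+\deg\ff$ satisfying the Riemann hypothesis \cite[Chapter 9]{Ros}. Hence $\sum_{P\in\mathcal{Q}_i}\chi(P)=O(\Xi q^{j_i/2})$. The claims follow from the Weil bound for $C$ and orthogonality of characters.
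\end{proof}

We combine this with the following dictionary. Let $\cL$ be a line bundle, and let $\varrho$ be a residue class of local sections modulo $\ff$. Suppose that $\varrho$ vanishes exactly on a divisor $W_0$, and that $\ff-W_0$ is effective with the same support as $\ff$. Then $\sigma\mapsto\dv\sigma-W_0$ is a bijection from the global sections with residue $\varrho$ to the effective divisors, prime to $\ff$, in one class of $\Cl_{\ff-W_0}$. If $\deg\cL>\deg\ff+2g-2$, there are exactly $q^{\deg\cL+1-g-\deg\ff}$ such sections.

For a reduced curve $\Gamma$ we apply the dictionary on the normalization, with $\ff$ at least the conductor. Then $\cO(-\ff)$ is an ideal of $\cO_\Gamma$, and a section descends to $\Gamma$ as soon as its residue does. The degree of the conductor is at most twice the $\delta$-invariant \cite[Chapter IV]{SerAG}.

We also need Schur's test, which is immediate from the Cauchy--Schwarz inequality.

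\begin{lem}\label{lem:schur}
Let $\nu$ and $\nu'$ be measures on two finite sets, and let $\theta$ be a signed measure on their product. If the marginals of $|\theta|$ are at most $\epsilon\nu$ and $\epsilon\nu'$, then $|\theta(f\otimes f')|\leq\epsilon\|f\|_{L^2(\nu)}\|f'\|_{L^2(\nu')}$.
\end{lem}

\section{Proof of Proposition~\ref{prop:local}}\label{sec:local}

Let $c$ be admissible and zero on good flags, and put $\bar c(\beta)=c(\beta)/\deg\beta$. Fix a closed point $P\in Y$, with completed local ring $(\widehat\cO,\fm_P)$. A flag $\beta$ with center $P$ is a branch of a curve, and has an irreducible equation $\varphi_\beta\in\widehat\cO$. For coprime $f,f'\in\widehat\cO$ put $i(f,f')=\dim_{\FF_q}\widehat\cO/(f,f')$, so that $i(\varphi_\beta,f)=\deg\beta\cdot\ord_\beta f$. Since $\widehat\cO$ is compact, every element close enough to an irreducible one is irreducible.

Call $u\in K^\times$ \emph{adapted} if it is regular and vanishes at $P$, and its divisor on $Y$ has no special component. For $\varphi\in\fm_P$ coprime to $u$, consider the weighted average
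\[
A_u(\varphi)=\frac{1}{i(u,\varphi)}\sum_\beta v_\beta(u)\,i(\varphi_\beta,\varphi)\,\bar c(\beta).
\]
Here $\beta$ runs over the branches of $u$ at $P$, and $v_\beta(u)$ is the multiplicity of $\beta$.

\begin{lem}\label{lem:average}
Let $u,u'$ be adapted, and let $\varphi\in\cO_{Y,P}$ be irreducible in $\widehat\cO$ and coprime to $uu'$. Then $A_u(\varphi)=A_{u'}(\varphi)$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the union of the supports of $\dv u$ and $\dv u'$. It is stable under $\Delta$. Let $\Theta\subseteq\Gamma$ be a finite set that meets every component and contains $P$, the singular points of $\Gamma$, and $\Gamma\setminus Y_U$. Choose $N$ so large that every element congruent to $\varphi$ modulo $\fm_P^N$ is irreducible and has the same intersection numbers as $\varphi$ with the branches of $\Gamma$.

We claim that a high power of an ample line bundle, trivialized near $\Theta$, has sections $B_0,B_1$ with the following properties.
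\begin{enumerate}
\item $B_1\equiv\varphi$ modulo $\fm_P^N$, the section $B_1$ has no other zero in $\Theta$, and $B_0$ has no zero in $\Theta$.
\item The zeros of $B_0B_1$ on $\Gamma\setminus\Theta$ are simple, have trivial stabilizers in $\Delta$, and lie in distinct $\Delta$-orbits.
\end{enumerate}
To see this, prescribe jets as in (1), and pass to their residues modulo a sufficiently large fixed $\ff$ on the normalization of $\Gamma$. On each component, choose the rest of the divisor to be a single point in the required ray class. If this point has norm $Q$, then Lemma~\ref{lem:weil} provides $\gg Q/\log Q$ choices. Only $O(Q^{1/2})$ of them have a nontrivial stabilizer, because the image of such a point in $U$ has norm at most $Q^{1/2}$. So (2) can be arranged. The resulting sections of $\Gamma$ glue with the prescribed jets, and they lift to $Y$ by Serre vanishing.

At a zero as in (2), the flag on $\Gamma$ is good. So is the flag on $\dv(B_0B_1)$, since this divisor contains no other point of the orbit. Therefore only flags with center $P$ contribute to the equation $c(\cyc\{u,B_1/B_0\})=0$. It reads $A_u(\varphi)=\bar c(\beta')$, where $\beta'$ is the unique branch of $B_1$ at $P$. The same holds for $u'$.
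\end{proof}

Now let $u,u'$ be adapted and coprime in $\widehat\cO$, and let $\beta$ be a branch of $u$. Let $\varphi\in\cO_{Y,P}$ tend to $\varphi_\beta$ while staying coprime to $uu'$. Then $A_u(\varphi)$ tends to $\bar c(\beta)$, and $A_{u'}(\varphi)$ is eventually equal to $A_{u'}(\varphi_\beta)$. Thus $\bar c(\beta)$ is an average, with positive weights, of the values of $\bar c$ on all branches of $u'$. The same is true with $u$ and $u'$ interchanged. Looking at a branch where $\bar c$ is largest, we conclude that $\bar c$ is constant on the branches of $uu'$.

Any two non-special curves through $P$ occur in such a product. Indeed, by prime avoidance there is $f\in E^\times$ that is regular on the orbit $\Delta P$, vanishes on both curves, and is a unit along all special curves. Take $u=N_{E/K}f$. Take $u'=N_{E/K}f'$, where $f'$ is regular on $\Delta P$, vanishes at $P$, and is a unit along the special curves and the components of $\dv u$.

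Hence $\bar c$ takes a single value on the flags with center $P$ that lie on non-special curves. After subtracting a trivial function, we may assume that $c$ vanishes on all flags on non-special curves.

Finally, let $C$ be special and $r\in\kappa(C)^\times$. Choose $u\in K^\times$ with $v_C(u)\neq0$. By weak approximation, choose $b\in E^\times$ restricting to $r$ on $C$ and to $1$ on the other special curves. Then $0=c(\cyc\{u,b\})=v_C(u)\,c(\dv r)$. So $c$ kills every principal divisor on every curve, and hence kills $\cyc(K_2(E))$.\qed

\section{The sieve}\label{sec:sieve}

In this section and the next, we fix a closed sum $\xi$ of good flags and an admissible function $c$. Our aim is to show that $c(\xi)=0$. Let $\Sigma$ be the set of centers of the flags in $\xi$.

\subsection{Preparations}
Replacing $s$ by $s+t^N$ changes neither the affine plane nor the line $t=0$. We may therefore assume that $s$ is nonconstant on each curve $C$ occurring in $\xi$.

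Choose nonconstant $z_1,z_2\in\FF_\ell[s]$ with $\deg z_2=\deg z_1+1$, both divisible by all primes of $\FF_\ell[s]$ below $\Sigma$. We require that the graphs $t=z_1$ and $t=z_2$ meet $U$ and differ from the curves $\pi(C)$. They avoid $\pi(\Sigma)$, since $t\neq0$ on $U$. For each $C$ in $\xi$, multiply an irreducible equation of $\pi(C)$ by suitable integer powers of $t-z_1$ and $t-z_2$. This gives $u_C\in K^\times$ that has neither a zero nor a pole along $s=\infty$ and $t=\infty$ in $X=\PP^1\times\PP^1$.

A finite extension $E'$ of the constants of $E$ takes $\xi$ to a closed sum of good flags. Push-forward maps $\cR_{E'}$ into $\cR_E$, because $N_{E'/E}\{u,b\}=\{u,N_{E'/E}b\}$. So it suffices to prove Proposition~\ref{prop:global} after such an extension. Accordingly, we assume from the outset that the points of $\Sigma$ are $\FF_q$-rational, and that all curves above the $\pi(C)$ and above the two graphs are geometrically irreducible over $\FF_q$.

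Let $\pi\colon S\to X$ be the normalization of $X$ in $E$. It is a Cohen--Macaulay surface containing $Y_U$. Put $d=[E:\FF_q(s,t)]$, and write $\tD=\pi^*D$ for a divisor $D$ on $X$. If $D$ is reduced and all its components meet $U$, then $\tD$ is reduced. For $C,C'$ occurring in $\xi$, let $\Gamma_{C,C'}$ be the preimage of the union of the closures of $\pi(C)$, $\pi(C')$ and the two graphs. These finitely many curves are called the \emph{fixed curves}.

Let $\cO(n,m)$ be the line bundle of forms of degree $n$ in $t$ and $m$ in $s$. There is $a_0$ such that
\begin{equation}\label{eq:vanish}
\rmH^1(S,\pi^*\cO(a,b))=0\qquad\text{for all }a,b\geq a_0,
\end{equation}
as one sees by resolving $\pi_*\cO_S$ by sums of line bundles.

Every flag defines a valuation of rank two, which has a center on $S$. For Cartier divisors $D,Z$ on $S$ without a common component, put
\[
\langle D,Z\rangle=\sum_{x\in S}c\bigl(\cyc_x\{f_x,g_x\}\bigr).
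\]
Here $f_x,g_x$ are local equations at the closed point $x$, and $\cyc_x$ is the part of $\cyc$ centered at $x$. If one entry is a unit at $x$, this part is zero. So the pairing is well defined and biadditive. A transversal intersection at $x\in Y_U$ contributes $c(D,x)-c(Z,x)$. Admissibility gives
\begin{equation}\label{eq:pairing}
\langle\dv u,\dv b\rangle=0\qquad(u\in K^\times,\ b\in E^\times)
\end{equation}
whenever the two divisors have no common component.

A closed point $P\in Y_U$ is \emph{generic} if $s(P)$ generates $\kappa(P)$ over $\FF_\ell$. The prime of $\FF_\ell[s]$ below it, called \emph{the prime of $P$}, then has norm $|P|$. A curve of bounded positive degree over the $s$-line has only $O(q^{i/2})$ non-generic points of degree $i$ in $Y_U$. By the Lang--Weil estimate, $Y_U$ has $(1+o(1))q^{2i}/i$ generic points of degree $i$. Put
\[
w(P)=\deg P/|P|.
\]

\subsection{Two families of curves}
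We choose an integer $n$, then a large integer $M$, and finally let $j\to\infty$. All symbols $o(\cdot)$ and $O(\cdot)$ below refer to $j\to\infty$. They are uniform in all the curves, points and sections that vary with $j$. Put
\[
h=10ej,\qquad m=Mj+2,\qquad \cL=\pi^*\cO(n,m).
\]

By Chebotarev's theorem, there are closed points $x_1,\dots,x_b\in U$ with the following properties. Their residue fields are generated by $s$, and their primes are distinct and do not lie below $\Sigma$. Their Frobenius classes exhaust $\Delta$. Two of them split completely and have coprime degrees over $\FF_q$.

Let $\fm$ be the product of all primes of $\FF_\ell[s]$ of norm at most $j$. Then $\deg\fm\leq2j$. Let $\cD$ be the set of closures in $X$ of the graphs $t=z(s)$, where $z\in\FF_\ell[s]$ satisfies:
\begin{itemize}
\item $z$ is monic of degree $h$;
\item the graph passes through all the $x_i$;
\item $z$ is divisible by every prime factor of $\fm$ that is not the prime of some $x_i$.
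\end{itemize}
We have $|\cD|\geq q^{8j}$. As $D$ runs over $\cD$, the polynomial $z$ is equidistributed modulo any product of at most three primes of norm $q^j$ or $q^{j+1}$, repetitions allowed.

For large $j$, the members of $\cD$ avoid $\pi(\Sigma)$. The points $x_i$ force $\tD$ to be integral, since a subgroup of $\Delta$ that meets every conjugacy class is $\Delta$. They also force $\tD$ to be geometrically irreducible over $\FF_q$. The curve $\tD$ has degree $d$ over the $s$-line over $\FF_q$ and arithmetic genus $O(j)$. It is smooth in $Y_U$, and it has $O(j)$ points outside $Y_U$.

Let $V$ be the divisor $\{\fm=0\}+\{s=\infty\}$ on $X$. The set $T$ of points of $\tD$ above $V$ does not depend on $D\in\cD$. Every other closed point of $\tD$ has norm greater than $j$. Put
\[
\cZ=\{B\in\rmH^0(S,\cL): B\text{ vanishes at no point of }T\},\qquad Z_B=\dv B.
\]
No $Z_B$ contains a curve $\tD$ with $D\in\cD$. Hence \eqref{eq:pairing} gives functions $a$ and $b$ with
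\begin{equation}\label{eq:ab}
\langle\tD,Z_B\rangle=a(D)+b(B)\qquad(D\in\cD,\ B\in\cZ).
\end{equation}

The degree of $\cL$ on $\tD$ is $d(nh+m)=kj+2d$, where $k=d(10en+M)$. For $1\leq i\leq k$, put $j_i=j+1$ if $i\leq2d$ and $j_i=j$ otherwise. Let $\cP_i$ be the set of generic points of degree $j_i$. Points of these sets are called \emph{large}.

\begin{defn}
A \emph{splitting} of $B\in\cZ$ on $D\in\cD$ is a tuple $W=(P_1,\dots,P_k)\in\prod\cP_i$ of points with distinct primes such that $\dv(B|_{\tD})=\sum P_i$.
\end{defn}

Let $A\subseteq\{1,\dots,k\}$ with $|A|\leq2$, and let $P_A=(P_i)_{i\in A}$ be points $P_i\in\cP_i$ with distinct primes. We write $R(D,B;P_A)$ for the number of splittings with these entries. We write $\cD(P_A)$ for the set of $D\in\cD$ through their images, so that $|\cD(P_A)|=|\cD|/\prod_{i\in A}|P_i|$. Let $\rho_D$ be the mean of $R(D,B;\emptyset)$ over $B\in\cZ$.

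\subsection{Equidistribution}
\begin{defn}
A \emph{condition} is a pair $\omega=(\Gamma,B_\Gamma)$ of the following kind. The curve $\Gamma$ is a sum of at most two distinct curves, each of which is a fixed curve or some $\tD$ with $D\in\cD$, and at most one of which is fixed. The section $B_\Gamma\in\rmH^0(\Gamma,\cL)$ has only simple zeros on each component of $\Gamma$. These zeros lie at smooth points of the component, and they are large or belong to $\Sigma$.

The condition is \emph{simple} if $\Gamma$ has at most one summand and the zeros of $B_\Gamma$ lie in distinct fibres of $\pi$. The empty condition is allowed.

A tuple $P_A$ is \emph{compatible} with $\omega$ if each $P_i$ either lies outside $\Gamma$, or is a zero of $B_\Gamma$ and is the only one in its fibre of $\pi$.
\end{defn}

The number of zeros of $B_\Gamma$ is $O(1)$, and none of them lies in $T$. We write $\EE_\omega$ for the mean over all $B\in\cZ$ with $B|_\Gamma=B_\Gamma$. We write $\EE_{\omega,P_A}$ for the mean over those $B$ that also vanish at $P_A$. The proofs of the next two lemmas show that these sets are nonempty.

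By \eqref{eq:vanish}, we can fix $n$ so that, for all large $M$, restriction
\begin{equation}\label{eq:onto}
\rmH^0(S,\cL)\longrightarrow\rmH^0(\Gamma+\tD,\cL)
\end{equation}
is onto for every such $\Gamma$ and every $D\in\cD$. We also take $n$ at least as large as the $t$-degree of the corresponding divisors on $X$.

\begin{lem}\label{lem:point}
Let $P_A$ be compatible with $\omega$, with $|A|\leq1$. Let $P'$ be a large point outside $\Gamma$ and outside the fibre of $P_A$. Then $B(P')=0$ with probability $1/|P'|$ for $\EE_{\omega,P_A}$.
\end{lem}

\begin{proof}
Choose $D\in\cD(P_A)$ not passing through $\pi(P')$. We may add to $B$ any section from $X$ that is a multiple of the equation of $\Gamma+\tD$. For large $M$ these multiples take every value at $P'$, because $s$ generates $\kappa(P')$.
\end{proof}

Let $P_A$ be compatible with $\omega$. Call $D\in\cD(P_A)$ \emph{regular} if $\tD\not\subseteq\Gamma$ and the zero scheme of $B_\Gamma$ meets $\tD$ exactly in the reduced set $\{P_i\}_{i\in A}\cap\Gamma$. For the empty condition every $D$ is regular.

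\begin{lem}\label{lem:count}
If $M$ is large enough, then the following hold.
\begin{enumerate}
\item All but a proportion $O(q^{-j})$ of the members of $\cD(P_A)$ are regular.
\item For regular $D$ one has $\EE_{\omega,P_A}R(D,B;P_A)=(1+o(1))\,\rho_D\prod_{i\in A}j_i$.
\item One has $\rho_D\geq j^{-O(1)}$ for all $D\in\cD$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) No $\tD$ meets $\Sigma$. A large zero of $B_\Gamma$ other than the $P_i$ lies in none of their fibres, so it lies on a proportion at most $q^{-j}$ of the curves $\tD$. At a point $P_i\in\Gamma$, the zero scheme of $B_\Gamma$ has a tangent space of dimension at most one. Tangency to it is a congruence on $z$ modulo the square of the prime of $P_i$, and it holds for a proportion at most $q^{-j}$.

(2) Let $C$ be the normalization of $\tD$, with genus $g$ and class number $H_0$. Let $\ff$ be the sum of the conductor, the pull-backs of $\Gamma$ and $V$, and $2\sum_{i\in A}P_i$. Then $g+\deg\ff\leq\kappa j$ for a constant $\kappa$ that is \emph{independent of $M$}.

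By \eqref{eq:onto}, the section $B|_{\tD}$ is uniformly distributed among the sections that agree with $B_\Gamma$ on $\Gamma\cap\tD$, vanish at $P_A$, and do not vanish on $T$. For large $M$ we have $\deg\cL|_C>\deg\ff+2g$. So the residue of $B$ modulo $\ff$ is uniformly distributed among the residues on $\tD$ with these properties. Given the residue, $B|_C$ is uniformly distributed among the sections with that residue.

Call a residue \emph{clean} if it has a simple zero at each $P_i$, $i\in A$, and no other zero. If the residue is not clean, then $R(D,B;P_A)=0$. By regularity, cleanness can fail only at a singular point outside $T$ or at some $P_i$, and at such a point $x$ it fails with probability at most $1/|x|$. The points of $\ff$ not above $T$ have norm greater than $j$ and total degree $O(j)$. There are therefore $O(j/\log j)$ of them, and
\begin{equation}\label{eq:W}
\sum_{y\mid\ff,\ y\text{ not above }T}|y|^{-1}=O(1/\log j).
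\end{equation}
So the residue is clean with probability $1-o(1)$.

Fix a clean residue, and put $\ff'=\ff-\sum_{i\in A}P_i$ and $J=\sum_{i\notin A}j_i$. The sections with this residue correspond to the $q^{J+1-g-\deg\ff'}$ effective divisors in one class of $\Cl_{\ff'}$. We count the tuples $(P_i)_{i\notin A}$ of generic points with sum in this class by Lemma~\ref{lem:weil}. The main term is
\[
(1+o(1))\,q^J\Big/\Bigl(H_{\ff'}\prod_{i\notin A}j_i\Bigr),
\]
and the error is $j^{O(1)}q^{J/2}$. Here $H_{\ff'}\leq q^{\kappa'j}$ with $\kappa'$ independent of $M$, whereas $J\geq(k-2)j$. So the error is negligible once $M$, and with it $k$, is large. The same estimate with two more entries fixed shows that tuples with a repeated prime are negligible.

Using \eqref{eq:ray} and \eqref{eq:W}, we obtain
\[
\EE_{\omega,P_A}R(D,B;P_A)=\frac{(1+o(1))\,\theta_D}{\prod_{i\notin A}j_i},
\]
where
\[
\theta_D=\frac{(q-1)q^{g-1}}{H_0}\prod_{y\text{ above }T}(1-|y|^{-1})^{-1}.
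\]
The number $\theta_D$ depends only on $D$. Comparison with the case where $\omega$ and $A$ are empty proves (2).

(3) The zeta function of $C$ is bounded coefficientwise by the $d$-th power of the zeta function of $\PP^1_{\FF_q}$. Counting effective divisors of degree $2g+1$ gives $H_0\ll q^g(g+1)^{2d}$. Hence $\theta_D\geq j^{-O(1)}$.
\end{proof}

From now on $M$ and $k$ are fixed. We also take $M$ large enough for the requirement in Section~\ref{sec:end}.

\subsection{Typical sections}
For $B$ vanishing at $P_A$, put
\[
N_A(B;P_A)=\frac1{|\cD(P_A)|}\sum_{D\in\cD(P_A)}\frac{R(D,B;P_A)}{\rho_D\prod_{i\in A}j_i}.
\]
We write $N_i$ and $N_{ii'}$ for $A=\{i\}$ and $A=\{i,i'\}$, and we set $N_{ii'}=0$ on pairs with a common prime. Always $0\leq N_A\leq j^{O(1)}$.

\begin{lem}\label{lem:variance}
If $\omega$ is simple and $P_A$ is compatible with it, then
\[
\EE_{\omega,P_A}(N_A-1)^2=o(1).
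\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:count}, the mean of $N_A$ is $1+o(1)$ under any condition with which $P_A$ is compatible. For the second moment, expand one factor $N_A$ as a sum over $D$. A term with $\tD=\Gamma$ is negligible. For any other $D$, condition further on $B|_{\tD}$, assuming that it has a splitting with entries $P_A$. This gives a condition with curve $\Gamma+\tD$. The tuple $P_A$ is compatible with it, because the whole fibre of $P_i$ lies on $\tD$. So the second factor has conditional mean $1+o(1)$, and the second moment is $1+o(1)$.
\end{proof}

Put $\varepsilon=1/(4k^2)$. For a zero $P\in\cP_i$ of $B$, let
\[
\delta_i(B,P)=|N_i(B;P)-1|+\sum_{i'\neq i}\ \sum_{P'\in\cP_{i'},\,B(P')=0}w(P')\,|N_{ii'}(B;P,P')-1|.
\]
A large zero $P$ of $B$ is \emph{typical for $B$} if $\delta_i(B,P)\leq\varepsilon$ for every $i$ with $P\in\cP_i$. The section $B$ is \emph{typical} if, for every $i$, its non-typical zeros in $\cP_i$ have total $w$-mass at most $\varepsilon$.

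\begin{lem}\label{lem:typical}
Let $\omega$ be simple. With probability $1-o(1)$ for $\EE_\omega$, the section $B$ is typical and all large zeros of $B_\Gamma$ are typical for $B$.
\end{lem}

\begin{proof}
Let $P\in\cP_i$ be compatible with $\omega$. We show that $\EE_{\omega,P}\,\delta_i(B,P)=o(1)$. Note that
\[
\sum_{P'\in\cP_{i'}}w(P')/|P'|=1+o(1).
\]
By Lemmas~\ref{lem:point} and~\ref{lem:variance}, the first term of $\delta_i$ contributes $o(1)$, and so do the points $P'\notin\Gamma$ whose prime differs from that of $P$.

The remaining possible zeros $P'$ are of two kinds. There are $O(1)$ points that are zeros of $B_\Gamma$ or lie in the fibre of $P$. There are $O(q^j)$ further points with the same prime as $P$, each of which is a zero with probability $1/|P'|$. Together they contribute $j^{O(1)}q^{-j}$.

So, given that $B(P)=0$, the point $P$ is typical with probability $1-o(1)$. Apply this to the large zeros of $B_\Gamma$. Then sum it over $P\notin\Gamma$ with the weights $w(P)/|P|$, and use Markov's inequality.
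\end{proof}

\section{Rigidity and the proof of Proposition~\ref{prop:global}}\label{sec:rigid}

\subsection{The second moment argument}
If $P$ is typical for $B$, then $P$ occurs in a splitting of $B$. So $Z_B$ is smooth at $P$, and $c(Z_B,P)$ is defined. The next statement is exact, although its proof uses estimates.

\begin{prop}\label{prop:rigid}
Let $j$ be large. There is a function $\eta$ on large points, and for each typical $B$ there are numbers $b_j(B)$ and $b_{j+1}(B)$, such that
\[
c(Z_B,P)=\eta(P)+b_{\deg P}(B)
\]
whenever $P$ is typical for $B$.
\end{prop}

\begin{proof}
Let $\Omega$ be the set of triples $(D,B,W)$ in which $W=(P_1,\dots,P_k)$ is a splitting of $B$ on $D$. Give each triple the mass $1/(|\cD||\cZ|\rho_D)$. This defines a probability measure $\mu$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu)$. By \eqref{eq:ab}, we have on $\Omega$
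\[
\sum_ic(\tD,P_i)-a(D)=\sum_ic(Z_B,P_i)+b(B).
\]
Subtract from this function its orthogonal projection $\sum_i\eta_i(P_i)$ onto the span of the functions of a single $P_i$, and call the result $F$. Then $F$ depends only on $(D,W)$, and it is orthogonal to every function of a single $P_i$.

Let $\Omega'\subseteq\Omega$ consist of the triples for which $B$ is typical and every $P_i$ is typical for $B$. Lemma~\ref{lem:typical}, applied to the conditions $(\tD,B|_{\tD})$, shows that $\Omega\setminus\Omega'$ has conditional probability $o(1)$ given $(D,W)$. Hence
\begin{equation}\label{eq:bad}
\|F\,1_{\Omega\setminus\Omega'}\|\leq o(1)\|F\|.
\end{equation}

\emph{Step 1. One can write $F=\sum_i\psi_i(D,P_i)$ with $\sum_i\|\psi_i\|^2\leq2\|F\|^2$.}

Write $F=f_0(D)+\sum f_i(D,P_i)$, where each $f_i$ with $i\geq1$ has mean zero given $D$. Apply Lemmas~\ref{lem:point} and~\ref{lem:count} to the empty condition. Given $D$, the point $P_i$ has law $(1+o(1))w$ on $\cP_i\cap\tD$. The pair $(P_i,P_{i'})$ has law $(1+o(1))w\otimes w$, except that pairs with a common prime do not occur. Each point belongs to $O(1)$ such pairs. By Lemma~\ref{lem:schur},
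\[
|(f_i,f_{i'})|\leq o(1)\|f_i\|\|f_{i'}\|\qquad(i\neq i').
\]
Now absorb $f_0$ into $f_1$.

\emph{Step 2. On $\Omega'$ one can write $F=\sum_i\gamma_i(B,P_i)$ with}
\begin{equation}\label{eq:gamma}
\mathcal{N}^2:=\frac1{|\cZ|}\sum_{i,B,P}w(P)\gamma_i(B,P)^2\leq2\|F\|^2.
\end{equation}
Here $\gamma_i(B,P)$ is zero unless $B$ is typical and $P$ is typical for $B$. In that case it equals $c(Z_B,P)-\eta_i(P)$ plus a constant that depends on $i$ and $B$.

To prove this, fix a typical $B$ that has a typical zero. By the definitions,
\[
|\cZ|\,\mu(B,\,P_i=P)=w(P)N_i(B;P)
\]
and
\[
|\cZ|\,\mu(B,\,P_i=P,\,P_{i'}=P')=w(P)w(P')N_{ii'}(B;P,P').
\]
Let $N_i'$ and $N'_{ii'}$ be the corresponding densities for $\mu|_{\Omega'}$. For typical $P$, the triples with a non-typical entry contribute to $N_i(B;P)$ at most
\[
\sum_{i'\neq i}\ \sum_{P'\text{ non-typical}}w(P')N_{ii'}(B;P,P')\leq k\varepsilon.
\]
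Hence, for typical $P$ and each $i'\neq i$,
\[
|N_i'(B;P)-1|\leq(k+1)\varepsilon,\qquad\sum_{P'\text{ typical}}w(P')|N'_{ii'}(B;P,P')-1|\leq(k+1)\varepsilon.
\]
In particular, $B$ occurs in $\Omega'$, so every $\cP_i$ contains a typical zero of $B$. We can therefore choose the constants in the $\gamma_i$, with sum $b(B)$, so that the $k$ numbers $w(\gamma_i):=\sum_Pw(P)\gamma_i(B,P)$ are equal. By Lemma~\ref{lem:schur}, the contribution of $B$ to $|\cZ|\,\|F1_{\Omega'}\|^2$ is then at least
\[
\bigl(1-k(k+1)\varepsilon\bigr)\sum_iw(\gamma_i^2)+\sum_{i\neq i'}w(\gamma_i)w(\gamma_{i'})\ \geq\ \frac12\sum_iw(\gamma_i^2).
\]
Summing over $B$ gives \eqref{eq:gamma}. Also $\|\gamma_i\|\leq2\mathcal{N}$, since $N_i\leq1+\varepsilon$ at typical points.

\emph{Step 3. For each $i$ one has $|(F,\gamma_i)|\leq o(1)\|F\|\,\mathcal{N}$.}

Let $P\in\cP_i$ and $B(P)=0$. Let $\lambda_{B,P}$ be the measure that gives the mass $1/(|\cD(P)|\rho_Dj_i)$ to each pair $(D,W)$ in which $W$ is a splitting of $B$ on $D$ with $i$-th entry $P$. Then
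\[
(F,\gamma_i)=\frac1{|\cZ|}\sum_{B,P}w(P)\gamma_i(B,P)\lambda_{B,P}(F).
\]
Write $\EE_P$ for $\EE_{\omega,P}$ with $\omega$ empty. By Cauchy--Schwarz, it is enough to prove that
\begin{equation}\label{eq:goal}
\sum_{P\in\cP_i}\frac{w(P)}{|P|}\,\EE_P\bigl(\lambda_{B,P}(F)^2\bigr)\leq o(1)\|F\|^2.
\end{equation}
Put $\lambda_P=\EE_P\lambda_{B,P}$. The image of $\mu|_{\{P_i=P\}}$ on pairs $(D,W)$ is $(w(P)/|P|)\lambda_P$. Therefore $\lambda_P(F)=0$.

Let $\omega$ be a simple condition with which $P$ is compatible, and fix $i'$. Consider the image of $\EE_{\omega,P}\lambda_{B,P}$ under $(D,W)\mapsto(D,P_{i'})$. We claim that it is within $o(1)$, in total variation, of a measure that does not depend on $\omega$.

By Lemma~\ref{lem:count}, its total mass is $1+o(1)$, and each regular $D$ has mass $(1+o(1))/|\cD(P)|$. This settles the case $i'=i$. For $i'\neq i$, let $D$ be regular, and let $P'\in\cP_{i'}\cap\tD$ lie outside $\Gamma$ and have a prime different from that of $P$. Then $D$ is also regular for $(P,P')$. By Lemmas~\ref{lem:point} and~\ref{lem:count}, the pair $(D,P')$ has mass $(1+o(1))w(P')/|\cD(P)|$. These pairs already carry the mass $1+o(1)$, and the claim follows.

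Now let $\Lambda_P=\EE_P(\lambda_{B,P}\otimes\lambda_{B,P})$, a symmetric measure. Given the first factor $(D,W)$ and the section $B|_{\tD}$, the second factor has the measure $\EE_{\omega,P}\lambda_{B,P}$, with $\omega=(\tD,B|_{\tD})$. Push $\Lambda_P-\lambda_P\otimes\lambda_P$ forward to pairs $((D,P_{i'}),(D',P'_{i''}))$. By the claim, the absolute value of the result has first marginal at most $o(1)$ times the image of $\lambda_P$. By symmetry, the same holds for the second marginal. Lemma~\ref{lem:schur} gives
\[
\EE_P\bigl(\lambda_{B,P}(F)^2\bigr)=\sum_{i',i''}\Lambda_P(\psi_{i'}\otimes\psi_{i''})\leq\lambda_P(F)^2+o(1)\sum_{i'}\lambda_P(\psi_{i'}^2).
\]
Multiplying by $w(P)/|P|$, summing over $P$, and using Step 1 proves \eqref{eq:goal}.

\emph{Step 4. Conclusion.} By \eqref{eq:bad} and Steps 2 and 3,
\begin{align*}
(1-o(1))\|F\|^2\leq\|F1_{\Omega'}\|^2&=\sum_i(F,\gamma_i)-\sum_i(F1_{\Omega\setminus\Omega'},\gamma_i)\\
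&\leq o(1)\|F\|\,\mathcal{N}\leq o(1)\|F\|^2.
\end{align*}
So $F=0$ for large $j$, and all $\gamma_i$ vanish by \eqref{eq:gamma}. Take $\eta=\eta_1$ in degree $j+1$ and $\eta=\eta_k$ in degree $j$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:global}}\label{sec:end}
Fix a large $j$. Let $(C,P_0)$ and $(C',P_0)$ be two distinct flags occurring in $\xi$, and put $\Gamma=\Gamma_{C,C'}$. Since both flags are good, $C$ and $C'$ are not conjugate, and they are the only components of $\Gamma$ through $P_0$.

For a component $G$ of $\Gamma$, let $d_s(G)\geq1$ and $d_t(G)\geq0$ be its degrees for $\pi^*\cO(0,1)$ and $\pi^*\cO(1,0)$. For a large point $P\in G$, put $\phi_G(P)=c(G,P)-\eta(P)$.

We construct simple conditions on $\Gamma$ of two types. Let $\Theta$ be a finite set, independent of $j$, that meets every component and contains the singular points of $\Gamma$ and $\Gamma\setminus Y_U$. Prescribe the germ of a section at the points of $\Theta$ as follows.
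\begin{itemize}
\item In type I, the germ vanishes nowhere on $\Theta$.
\item In type II, it vanishes only at $P_0$, where it defines a smooth curve transversal to $C$ and $C'$. This is possible because there are at least three tangent directions.
\end{itemize}
By the dictionary of Section~\ref{sec:tools}, a section $B_\Gamma$ with these residues amounts to one effective divisor $W_G$ on each component $G$. It must lie in a prescribed ray class, for a modulus that is independent of $j$.

We take $W_G$ to be a sum of $Md_s(G)$ large points. The number of them that have degree $j+1$ is $nd_t(G)+2d_s(G)$, except that it is one less for $G=C,C'$ in type II. We require all these points to lie in distinct fibres of $\pi$. We have taken $M$ so large that at least three points of each $W_G$ have degree $j$. By Lemma~\ref{lem:weil}, every ray class of degree $j$ or $j+1$ contains arbitrarily many large points as $j\to\infty$, so such divisors exist.

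By Lemma~\ref{lem:typical}, each such $B_\Gamma$ extends to a typical $B\in\cZ$ for which all points of all $W_G$ are typical. By \eqref{eq:pairing}, the number $\tau_C=\langle\dv u_C,Z_B\rangle$ does not depend on the section. The divisor of $u_C$ is principal, so
\[
\sum_Gv_G(u_C)d_s(G)=\sum_Gv_G(u_C)d_t(G)=0.
\]
Moreover $v_C(u_C)=1$ and $v_{C'}(u_C)=0$. We now compute $\tau_C$ by Proposition~\ref{prop:rigid}. In type I the terms $b_j(B)$ and $b_{j+1}(B)$ cancel, and we get
\begin{equation}\label{eq:I}
\tau_C=\sum_Gv_G(u_C)\,\phi_G(W_G).
\end{equation}
In type II we get
\begin{equation}\label{eq:II}
\tau_C=\sum_Gv_G(u_C)\,\phi_G(W_G)+c(C,P_0)-c(Z_B,P_0)+b_{j+1}(B)-b_j(B).
\end{equation}

Let $v_G(u_C)\neq0$. By \eqref{eq:I}, the sum $\phi_G(W_G)$ does not change when we vary $W_G$ subject to the rules above. Exchanging one point for another in the same class shows that $\phi_G(P)$ depends only on the ray class of $P$. Exchanging two points of degree $j$ shows that $\phi_G(P)+\phi_G(P')$ depends only on the class of $P+P'$. So in degree $j$, the function $\phi_G$ is a real-valued affine function on a coset of a finite group. It is therefore a constant $\phi_G^{(j)}$. It follows that $\phi_G$ is also a constant $\phi_G^{(j+1)}$ in degree $j+1$.

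Put $\lambda_C=\phi_C^{(j+1)}-\phi_C^{(j)}$. This number depends neither on $C'$ nor on $P_0$. Subtracting \eqref{eq:I} from \eqref{eq:II} gives
\[
c(C,P_0)-\lambda_C=c(Z_B,P_0)+b_j(B)-b_{j+1}(B).
\]
The same argument with $u_{C'}$, and with the same section $B$ of type II, gives the same right-hand side for $C'$.

Thus, on the flags occurring in $\xi$, the number $c(C,P_0)-\lambda_C$ depends only on $P_0$. All these flags have degree one, so $c$ agrees on them with a trivial function. Since $\xi$ is closed, $c(\xi)=0$. This holds for every admissible $c$, and therefore $\xi\in\cR_E$.\qed

\end{document}
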